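\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jy}{\langle y\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Unstable singularities that cannot be perturbed away]{Unstable singularities of the harmonic map heat flow that cannot be perturbed away}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theory of entropy and $F$-stability predicts that a geometric flow with generic initial data avoids unstable self similar singularities. We show that this is false for the harmonic map heat flow. For $3\leq n\leq 6$ we construct a smooth closed target such that, on every closed $n$-dimensional domain, a $C^1$ open set of initial maps blows up at a single point, at the type I rate, with only $F$-unstable and entropy unstable smooth shrinkers as tangent flows. These shrinkers can have arbitrarily many, arbitrarily negative eigenvalues. The open set meets every homotopy class and is dense among smooth maps in the energy topology.
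\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ and $N$ be closed Riemannian manifolds, with $n=\dim M\geq3$. We study the harmonic map heat flow
\begin{equation}\label{flow}
\begin{cases}
\partial_t w=\operatorname{tr}\nabla dw,&\text{in } M\times(0,T),\\
w(\cdot,0)=w_0\in C^\infty(M,N),
\end{cases}
\end{equation}
of Eells and Sampson \cite{ES}. The maximal time $T$ of smooth existence can be finite \cite{CG,CD}. In that case $x_*$ is a \emph{blow up point} if $|dw|$ is unbounded in every neighborhood of $(x_*,T)$, and the blow up is of \emph{type I} if
\[\sup_{M\times[0,T)}\sqrt{T-t}\,|dw|<\infty.\]
A \emph{tangent flow} at $(x_*,T)$ is a limit of the maps $w(\exp_{x_*}(\varsigma x),T+\varsigma^2t)$ along a sequence $\varsigma\to0$. By the work of Struwe \cite{St} and Grayson and Hamilton \cite{GH}, tangent flows at type I singularities have the form $W(x/\sqrt{-t})$, where $W:\R^n\to N$ solves
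\begin{equation}\label{shrinker}
\operatorname{tr}\nabla dW-\tfrac12\,dW(y)=0.
\end{equation}
A nonconstant smooth solution of \eqref{shrinker} is called a \emph{shrinker}. Fan \cite{Fan} found infinitely many shrinkers $\R^n\to\Sp^n$ for $3\leq n\leq6$; see also \cite{Ga}. One would like to know which shrinkers are seen by a generic solution.

For mean curvature flow, Colding and Minicozzi \cite{CM} introduced entropy and $F$-stability in order to answer this question. For embedded surfaces in $\R^3$ it is now a theorem that a generic initial surface meets only stable shrinkers \cite{CCMS,CCS,BK}. Zhang \cite{Zh} carried these notions over to \eqref{flow}. For $W:\R^n\to N$, set
\[
F_{x_0,t_0}(W)=\frac{t_0}{2}\int_{\R^n}|dW|^2\,\frac{e^{-|x-x_0|^2/4t_0}}{(4\pi t_0)^{n/2}}\,dx,\qquad
\Ent(W)=\sup_{x_0\in\R^n,\ t_0>0}F_{x_0,t_0}(W).
\]
Shrinkers are critical points of $F_{0,1}$, whose second variation defines the \emph{Jacobi operator} on the Gaussian $L^2$ space. Dilations and translations give it the eigenvalues $-1$ and $-1/2$. These only move the singular point, and the next definition discounts them.

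\begin{definition}
A shrinker $W$ is \emph{$F$-unstable} if it has a compactly supported variation $W_s$ such that
\[\frac{d^2}{ds^2}\Big|_{s=0}F_{x_s,t_s}(W_s)<0\]
for all variations $(x_s,t_s)$ of $(0,1)$. It is \emph{entropy unstable} if it has a compactly supported variation with $\Ent(W_s)<\Ent(W)$ for $s\neq0$.
\end{definition}

Boling, Kelleher and Streets \cite[Theorem 1.1]{BKS} proved that the two notions agree for non-cylindrical shrinkers whose energy density grows at most polynomially. In \cite{Zh,BKS} the stable shrinkers are studied as the models of generic singularities. This rests on the following question, the analogue for \eqref{flow} of Huisken's genericity conjecture, which to our knowledge has remained open.

\medskip
\noindent\textbf{Question.} Can type I singularities modeled on $F$-unstable shrinkers be avoided by an arbitrarily small perturbation of $w_0$?
\medskip

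Earlier results are consistent with a positive answer. Open sets of data with self similar blow up were constructed by Biernat, Donninger and Sch\"orkhuber \cite{BDS}, and then in \cite{GKS,AKS,Wi}. These sets are open in the corotational class, and the shrinker is linearly stable in that class. For the elliptic problem, Li \cite{Li} recently showed, under assumptions on the target, that generic boundary data force the link of each tangent map of a stable stationary map to have the least possible Morse index.

\subsection{Setting and main results}
We answer the question in the negative. No symmetry is imposed on the domain or on the data.

\begin{theorem}\label{main1}
Let $3\leq n\leq6$ and let $m\geq1$ be an integer. There is a smooth closed Riemannian manifold $N$ with the following property. For every closed $n$-dimensional Riemannian manifold $M$, there is a nonempty set $\mathcal O\subset C^\infty(M,N)$, open in the $C^1$ topology, such that for all $w_0\in\mathcal O$:
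\begin{enumerate}
\item the solution of \eqref{flow} blows up in finite time, at exactly one point, and the blow up is of type I;
\item every tangent flow at this point is generated by a smooth shrinker $W$ with $|dW(y)|\leq C(1+|y|)^{-1}$;
\item every such $W$ is $F$-unstable and entropy unstable, and its Jacobi operator has at least $m$ eigenvalues, counted with multiplicity, below $-m$.
\end{enumerate}
\end{theorem}

Thus neither a large index nor a fast rate of instability is enough to make a singularity non-generic. The examples are also not confined to a special part of the space of maps.

\begin{theorem}\label{main2}
The set $\mathcal O$ can be chosen so that every $w_*\in C^\infty(M,N)$ is the $W^{1,2}$ limit of maps in $\mathcal O$ homotopic to $w_*$.
\end{theorem}

\begin{remark}
The target is a warped product of $\Sp^n$ and a flat torus. Its metric is $C^\infty$ but not real analytic, and the proof depends on this. The theorems concern perturbations of the initial map. They do not concern piecewise flows as in \cite{CM}, where one may perturb again just before the singular time.
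\end{remark}

\subsection{Idea of the proof: stability on average}
The target carries a circle of shrinkers $W_\theta$ and finitely many transverse directions $a_1,\dots,a_k$. At each $\theta$, some of these directions are strongly unstable. But each single direction is unstable only on a short arc, and is stable on the rest of the circle. We arrange that the rescaled flow goes around the circle forever. A given direction then grows only during a small fraction of the time, and in the long run it decays exponentially.

The winding is produced by a spiral valley in the warping function. This device is due to White \cite{Wh}, who used it to construct nonunique tangent maps. Topping \cite{To1,To2} adapted it to the heat flow from surfaces. It is classical that a time dependent linear system can be stable although each of its frozen systems is unstable; see for example \cite{Wu}. Our task is to make the two effects work together for all nearby solutions of \eqref{flow}. The winding speed decays only like $1/\tau$ in the similarity time $\tau$, while each passage through an unstable arc amplifies errors by a factor $e^{c\tau}$. Hence the equations for the $a_i$ must be estimated with exponentially small errors. We do this with a discrete renormalization which uses a Lipschitz norm for the whole map and a separate Gaussian norm for each $a_i$.

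\section{Preliminaries}

We write $\jy=(1+|y|^2)^{1/2}$ and
\[d\gamma=(4\pi)^{-n/2}e^{-|y|^2/4}dy,\qquad \mathcal L=\Delta-\tfrac12y\cdot\nabla,\qquad P_\tau=e^{\tau\mathcal L}.\]
The norm of $L^q(\gamma)$ is $\|\cdot\|_q$. Let $X$ be the Banach space of scalar or vector valued Lipschitz functions on $\R^n$, with
\[\|\phi\|_X=\Big|\int\phi\,d\gamma\Big|+\|\nabla\phi\|_\infty .\]
Then $|\phi(y)|\leq C\|\phi\|_X\jy$. The semigroup $P_\tau$ preserves $\int\phi\,d\gamma$, and Mehler's formula gives
\begin{equation}\label{OU}
\|\nabla P_\tau\phi\|_\infty\leq e^{-\tau/2}\|\nabla\phi\|_\infty,\qquad
\|\nabla P_\tau\phi\|_\infty\leq C\tau^{-1/2}\|\phi\|_\infty.
\end{equation}
Nelson's hypercontractive inequality \cite{Ne} gives
\begin{equation}\label{hyper}
\|P_\tau\phi\|_4\leq\|\phi\|_2\qquad\text{if } e^\tau\geq3.
\end{equation}
For $0<\varepsilon<1$ we also have
\begin{equation}\label{interp}
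\|\jy^{-2}\phi\|_\infty\leq2\varepsilon\|\nabla\phi\|_\infty+C_\varepsilon\|\phi\|_2.
\end{equation}
For $|y|\leq1/\varepsilon$ this follows by averaging over $B_\varepsilon(y)$, and for other $y$ by comparing with $\phi(0)$.

On a complete $n$-manifold with $\operatorname{Ric}\geq-1$, the heat semigroup satisfies, for $0<t\leq1$,
\begin{equation}\label{heat}
\begin{gathered}
\|\nabla e^{t\Delta}\phi\|_\infty+\|e^{t\Delta}\phi-\phi\|_\infty\leq C(n)\|\nabla\phi\|_\infty,\\
\|\nabla e^{t\Delta}\phi\|_\infty\leq C(n)t^{-1/2}\|\phi\|_\infty ;
\end{gathered}
\end{equation}
see \cite{BGL}. For torus valued maps we apply these bounds on the universal cover of the domain.

We use the following standard facts about \eqref{flow}; see \cite{GH,LW}. The solution continues as long as $|dw|$ is bounded. A bound for $|dw|$ gives interior bounds for all derivatives. In particular, a bound for $t\geq t_0$ gives $|\nabla dw|\leq C(t-t_0)^{-1/2}$ for $t-t_0\leq1$, uniformly over domains of uniformly bounded geometry. Finally, there is the Bochner inequality
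\begin{equation}\label{Bochner}
(\partial_t-\Delta)|dw|^2\leq C(1+|dw|^2)|dw|^2.
\end{equation}

The construction starts from the first of Fan's shrinkers.

\begin{lemma}[\cite{Fan}]\label{existence}
Let $3\leq n\leq6$. There is a smooth map $U:\R^n\to\Sp^n\subset\R^{n+1}$,
\[U(y)=\Big(\sin f(|y|)\frac{y}{|y|},\ \cos f(|y|)\Big),\]
such that $\mathcal LU+|\nabla U|^2U=0$. Here $f(0)=0$, $f'>0$, $f<\pi$, and $f$ takes the value $\pi/2$. Moreover,
\begin{equation}\label{decay}
|\nabla^jU|\leq C_j\jy^{-j}\qquad\text{for all } j\geq1.
\end{equation}
\end{lemma}

A proof is included in Appendix A. From now on $U$ is fixed, and $e_0=|\nabla U|^2$. Note that $dU$ is everywhere injective, so $e_0>0$ and the image of $U$ is open.

\section{Linear analysis at the shrinker}

In this section we show that the only modes of $U$ which do not decay come from symmetries. They form the space
\[\mathcal K=\{(cy+\zeta)\cdot\nabla U+\Omega U:\ c\in\R,\ \zeta\in\R^n,\ \Omega\in\mathfrak{so}(n+1)\}\subset X.\]
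For $v:\R^n\to\R^{n+1}$, define
\begin{equation}\label{defL}
\mathbf Lv=\mathcal Lv+e_0v+\big(2\nabla U\cdot\nabla v-3e_0\,U\cdot v\big)U .
\end{equation}
The term with the factor $3$ is added to the linearized operator in order to damp the normal component. Indeed, the equation for $U$ gives
\begin{equation}\label{normal}
U\cdot\mathbf Lv=(\mathcal L-e_0)(U\cdot v).
\end{equation}
On tangent fields, meaning those with $U\cdot v=0$, the operator $-\mathbf L$ is the Jacobi operator of $U$. It is symmetric in $L^2(\gamma)$, with quadratic form
\[\mathcal Q(v)=\int(|\nabla v|^2-e_0|v|^2)\,d\gamma.\]
Differentiating the equation for $U$, we find
\begin{equation}\label{modes}
\mathbf L(y\cdot\nabla U)=y\cdot\nabla U,\qquad \mathbf L\,\partial_iU=\tfrac12\partial_iU,\qquad \mathbf L(\Omega U)=0.
\end{equation}

\subsection{The spectrum}
We bound the index of $\mathcal Q$ by that of a scalar operator. This is the comparison between the energy index and the spectral index of a map into a sphere, as used by Karpukhin \cite{Ka}.

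\begin{lemma}\label{spectrum}
If $V\in H^1(\gamma)$ is a tangent field and $\mathbf LV=\mu V$ with $\mu\geq0$, then $V\in\mathcal K$.
\end{lemma}

\begin{proof}
The scalar operator $H=-\mathcal L-e_0$ has discrete spectrum and annihilates the components of $U$. Decompose it into spherical harmonics. In degree one, the radial part $\sin f$ is positive, so $0$ is the lowest eigenvalue and $\sin f$ spans its eigenspace. It follows that $H$ is positive definite in all higher degrees.

In degree zero, the null function $\cos f$ vanishes at exactly one radius $s_1$. It is therefore a Dirichlet ground state both in $B_{s_1}$ and outside $B_{s_1}$. So $H\geq0$ on radial functions vanishing at $s_1$, which form a subspace of codimension one. On the other hand, the form of $H$ is negative on constants, and radial eigenvalues are simple. We conclude that $H$ has exactly one negative eigenvalue, with an eigenfunction $\phi_0$, and that $\ker H$ is spanned by the components of $U$.

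Let $E$ be the span of $y\cdot\nabla U,\partial_1U,\dots,\partial_nU$. It has dimension $n+1$, and $\mathcal Q$ is negative definite on it by \eqref{modes}. Since $\mathcal Q(v)\geq0$ whenever $\int v\phi_0\,d\gamma=0$, the map
\[E\to\R^{n+1},\qquad v\mapsto\int v\phi_0\,d\gamma,\]
is injective, hence bijective.

After subtracting its projection to $E$, we may assume that $V$ is orthogonal to $E$ in $L^2(\gamma)$, and therefore also with respect to $\mathcal Q$. Choose $V_1\in E$ with $\int(V-V_1)\phi_0\,d\gamma=0$. Then
\[0\leq\mathcal Q(V-V_1)=\mathcal Q(V)+\mathcal Q(V_1),\]
and both terms on the right are nonpositive. Thus $V_1=0$ and the components of $V$ lie in $\ker H$. This means $V=\Omega U$ for a constant matrix $\Omega$. Since $U\cdot\Omega U=0$ and the image of $U$ is open in $\Sp^n$, the matrix $\Omega$ is skew.
\end{proof}

\subsection{Decay in the Lipschitz norm}
By \eqref{decay},
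\begin{equation}\label{lower}
|(\mathbf L-\mathcal L)v|\leq C\jy^{-1}\|v\|_X .
\end{equation}
So \eqref{OU} and Duhamel's formula define a semigroup $S(\tau)$ of bounded operators on $X$ which solves $\partial_\tau v=\mathbf Lv$.

\begin{proposition}\label{linear}
There are $C>0$ and $\kappa\in(0,1/2]$ such that
\[\dist_X(S(\tau)v,\mathcal K)\leq Ce^{-\kappa\tau}\|v\|_X\qquad\text{for all } v\in X,\ \tau\geq0.\]
\end{proposition}

\begin{proof}
We have
\[S(1)-P_1=\int_0^1P_{1-s}(\mathbf L-\mathcal L)S(s)\,ds.\]
The integral over $[1-\varepsilon,1]$ has norm $O(\sqrt\varepsilon)$. By \eqref{lower} and Mehler's formula, the integral over $[0,1-\varepsilon]$ maps the unit ball of $X$ to functions bounded by $C_\varepsilon\jy^{-1}$ together with two derivatives. Such a set is precompact in $X$. Hence $S(1)-P_1$ is compact, and by \eqref{OU} the essential spectral radius of $S(1)$ is at most $e^{-1/2}$.

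Therefore $X=X_+\oplus X_-$, where $X_+$ is the finite dimensional spectral subspace of $S(1)$ for eigenvalues of modulus at least one, and $S(\tau)$ decays exponentially on $X_-$. It remains to show $X_+\subset\mathcal K$.

The space $X_+$ consists of smooth functions in $H^1(\gamma)$, and $\mathbf L$ acts on it as a matrix whose eigenvalues have nonnegative real part. By \eqref{normal}, the same is true for $\mathcal L-e_0$ acting on $\{U\cdot v:v\in X_+\}$. But $\mathcal L-e_0$ is negative definite, so this space is zero. Hence $X_+$ consists of tangent fields. There $\mathbf L$ is symmetric, so $X_+$ is spanned by eigenfields, and Lemma \ref{spectrum} applies.
\end{proof}

\section{A target with a circle of unstable shrinkers}

\subsection{The warping function}
For $\mu\in\R$, let $\Lambda(\mu)$ be the lowest eigenvalue of $-\mathcal L+\frac\mu2e_0$ on $L^2(\gamma)$. It is increasing in $\mu$, and $\Lambda(1)>0=\Lambda(0)$. Fix $K>0$ with
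\begin{equation}\label{defK}
\frac K2\int e_0\,d\gamma>m,
\end{equation}
and set
\[\alpha=\min\{\Lambda(1)/2,\ 1/5\},\qquad\beta=1-\Lambda(-K).\]
Next, fix an integer $l$ so large that $\nu=4\pi/l$ satisfies
\begin{equation}\label{defnu}
13\nu(\alpha+\beta)\leq\alpha/2.
\end{equation}
Choose a smooth $2\pi$-periodic function $\mu_0$ with values in $[-K,1]$, equal to $-K$ for $|\theta|\leq\pi/l$ and to $1$ for $2\pi/l\leq|\theta|\leq\pi$. Put $k=ml$ and
\[\mu_i(\theta)=\mu_0(\theta-2\pi i/l),\qquad i=1,\dots,k.\]
These functions have two properties.
\begin{itemize}
\item[(P1)] For each $\theta$, at least $m$ of the numbers $\mu_i(\theta)$ equal $-K$.
\item[(P2)] For each $i$, we have $\mu_i=1$ outside one arc of length $\nu$.
\end{itemize}

Fix a smooth cutoff $\chi_0:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\Gamma$ be a smooth $2\pi$-periodic function with $\Gamma(\xi)=\xi+\xi^2/2$ for $|\xi|\leq1$. Define
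\begin{equation}\label{defpsi}
\psi(r,\theta)=
\begin{cases}
\chi_0(r)\exp\big(-\frac1r+\Gamma(\frac1r-\theta)\big),&0<r\leq\pi,\\
0,&-\pi\leq r\leq0,
\end{cases}
\end{equation}
and extend it $2\pi$-periodically in $r$. It is smooth and vanishes to infinite order at $r=0$.

Write points of the flat torus $\T^{k+2}=(\R/2\pi\mathbb Z)^{k+2}$ as $b=(p,a)$, where $p=(r,\theta)$ and $a=(a_1,\dots,a_k)$. Set
\begin{equation}\label{defphi}
\varphi(b)=c_0+\psi(p)+\sum_{i=1}^k\mu_i(\theta)(1-\cos a_i),
\end{equation}
with $c_0$ so large that $\varphi\geq1$. Our target is
\[N=\big(\Sp^n\times\T^{k+2},\ \varphi(b)\,g_{\Sp^n}+|db|^2\big).\]
For $w=(u,b)$, the flow \eqref{flow} reads
\begin{equation}\label{system}
\begin{cases}
\partial_tu=\Delta u+|\nabla u|^2u+\nabla(\log\varphi(b))\cdot\nabla u,\\
\partial_tb=\Delta b-\frac12|\nabla u|^2D\varphi(b),
\end{cases}
\end{equation}
where $D$ denotes derivatives on the torus.

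\subsection{Instability}
The points $b_\theta=(0,\theta,0)$ are critical for $\varphi$. So $W_\theta=(U,b_\theta)$ is a shrinker for each $\theta$.

\begin{proposition}\label{unstable}
Each $W_\theta$ is $F$-unstable and entropy unstable, and its Jacobi operator has at least $m$ eigenvalues below $-m$.
\end{proposition}

\begin{proof}
First, $\Ent(U)=F_{0,1}(U)$. As in \cite[Lemma 7.3]{WWW}, this follows from monotonicity along the self similar solution. Struwe's formula \cite{St}, applied to $U(x/\sqrt{-t})$ between the times $-s$ and $-1$, gives
\[F_{x_0,t_0}(U)\leq F_{x_0/\sqrt s,\,1+(t_0-1)/s}(U),\]
and the right side tends to $F_{0,1}(U)$ as $s\to\infty$.

Let $I$ be the set of indices with $\mu_i(\theta)=-K$. Take $\phi\in C_c^\infty(\R^n,\R^k)$ with $\phi_i=0$ for $i\notin I$, and let $W^s=(U,(0,\theta,s\phi))$. By \eqref{defphi},
\[|dW^s|^2=\Big(c_0-K\sum_{i\in I}(1-\cos s\phi_i)\Big)e_0+s^2|\nabla\phi|^2 .\]
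Since $c_0F_{x_s,t_s}(U)\leq F_{0,1}(W_\theta)$, we obtain for any variation $(x_s,t_s)$
\begin{equation}\label{secondvar}
F_{x_s,t_s}(W^s)\leq F_{0,1}(W_\theta)+\frac{s^2}{2}\int\Big(|\nabla\phi|^2-\frac K2e_0|\phi|^2\Big)d\gamma+o(s^2),
\end{equation}
with equality if $(x_s,t_s)\equiv(0,1)$. Take for $\phi$ a nonzero constant vector times $\chi_0(|y|/\varrho)$, with $\varrho$ large. By \eqref{defK}, the integral in \eqref{secondvar} is then less than $-m\|\phi\|_2^2$. This proves $F$-instability. By (P1) such $\phi$ span a space of dimension at least $m$, so the min-max principle gives the eigenvalues.

Finally, $dW_\theta$ is bounded and injective, so $W_\theta$ is not cylindrical. It is therefore entropy unstable by \cite[Theorem 1.1]{BKS}, quoted in the introduction.
\end{proof}

\begin{remark}
A constant shift already lowers the entropy, because $\Ent(U,b)=\varphi(b)\Ent(U)$ for constant $b$.
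\end{remark}

\section{One step of renormalization}

In this section we follow a solution which is close to $W_\theta$ for a fixed amount of similarity time. We then change the center, the scale and the rotation so as to remove the modes in $\mathcal K$.

\subsection{Frames}
Let $g$ be the metric of $M$. A \emph{frame} consists of a point $x_0\in M$, a linear isometry $\iota:\R^n\to T_{x_0}M$, a small scale $\lambda>0$ and a rotation $Z\in SO(n+1)$. To work in this frame means to use the metric $\lambda^{-2}g$ and the coordinates $x\mapsto\exp_{x_0}(\lambda\iota x)$, and to replace $u$ by $Z^{-1}u$. With time rescaled accordingly, \eqref{system} is unchanged. We set
\[R=\lambda^{-1/2},\qquad\chi(x)=\chi_0(|x|/R).\]
On $B_{8R}$ the rescaled metric differs from the Euclidean one by $O(R^{-2})$ in $C^1$.

Given a map $w=(u,b)$, we fix a lift of $b$ to $\R^{k+2}$ on $B_{8R}$. It will be continued in time and restricted to the balls of later frames. Define
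\begin{gather*}
\mathcal D=|u(0)-U(0)|+\sup_M|du-\mathbf 1_{B_{2R}}dU|+\sup_M|db|,\\
\bar p=(\bar r,\bar\theta)=\frac{\int\chi p\,d\gamma}{\int\chi\,d\gamma},\qquad
A_i=\|\chi a_i\|_2,\qquad\mathcal A=\sum_{i=1}^kA_i .
\end{gather*}
We also put $\bar b=(\bar p,0)$ and
\[\mathcal U(x,t)=\chi(x/2)\,U(x/\sqrt{-t}),\]
extended by zero to all of $M$.

\subsection{The main estimate}

\begin{proposition}\label{step}
There are positive constants $\ell$, $C_1$ and $\delta_0$, depending only on $M$ and $N$, with the following property. Suppose that a smooth map satisfies, in some frame,
\begin{equation}\label{small}
\mathcal D+\mathcal A+|D\psi(\bar p)|+R^{-1/2}\leq\delta\leq\delta_0,\qquad\omega:=|D^2\psi(\bar p)|\leq\delta_0 .
\end{equation}
Then the solution starting from this map at the rescaled time $t=-1$ is smooth on $[-1,-e^{-\ell}]$. On this interval,
\begin{equation}\label{apriori}
|u(0,t)-U(0)|+|b(0,t)-\bar b|+\sup_M|\nabla(u-\mathcal U)|+\sup_M|\nabla b|\leq C_1\delta .
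\end{equation}
Moreover, there is a new frame with
\begin{equation}\label{newframe}
\frac{\dist_g(x_0,x_0')}{\lambda}+\Big|\frac{\lambda'}{\lambda}-e^{-\ell/2}\Big|+|Z'-Z|\leq C_1\delta,\qquad R'\geq e^{\ell/5}R,
\end{equation}
and with $\iota'$ the parallel transport of $\iota$, in which the map at time $-e^{-\ell}$ satisfies
\begin{gather}
\mathcal D'\leq\tfrac12\delta+C_1\big(\mathcal A+|D\psi(\bar p)|\big),\label{estD}\\
|\bar p'-\bar p+hD\psi(\bar p)|\leq C_1(\omega+\delta)\delta,\qquad h:=\frac\ell2\int e_0\,d\gamma,\label{estp}\\
A_i'\leq\frac{C_1}{R}+
\begin{cases}
e^{-\alpha\ell}A_i,&\text{if }\mu_i(\bar\theta)=1,\\
e^{\beta\ell}A_i,&\text{otherwise.}
\end{cases}\label{estA}
\end{gather}
\end{proposition}

It is essential that the additive error in \eqref{estA} is $C_1/R$, and not a power of $\delta$.

\begin{proof}
Constants denoted by $C_0$ are independent of $\ell$. Constants $C$, and those implicit in $O(\cdot)$, may depend on $\ell$. We assume $e^{\ell/4}\geq5$, and $\delta_0$ is chosen last. Note that $R^{-1}\leq\delta^2$. There are five steps.

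\textbf{Step 1:} Proof of \eqref{apriori}.

Let $v=u-\mathcal U$ and $\sigma=1+\dist(\cdot,x_0)$, and let $Y(t)$ be the left side of \eqref{apriori}. Initially $|b(0)-\bar b|\leq C_0(\mathcal D+\mathcal A)$, so $Y(-1)\leq C_0\delta$. By \eqref{decay},
\[|\nabla\mathcal U|\leq C\sigma^{-1},\qquad(\partial_t-\Delta)\mathcal U=|\nabla\mathcal U|^2\mathcal U+O(R^{-2}).\]
Since $|D\varphi(\bar b)|=|D\psi(\bar p)|\leq\delta$ and $|v|\leq2$, we have
\[|\nabla u|\leq C\sigma^{-1}+Y,\qquad|v|+|D\varphi(b)|\leq C\min\{1,(\delta+Y)\sigma\}.\]
Consequently,
\begin{equation}\label{product}
|\nabla u|\big(|v|+|D\varphi(b)|\big)\leq C(\delta+Y).
\end{equation}
The equation for $v$ is
\[(\partial_t-\Delta)v=|\nabla u|^2v+(|\nabla u|^2-|\nabla\mathcal U|^2)\,\mathcal U+\nabla(\log\varphi(b))\cdot\nabla u+O(R^{-2}).\]
Together with \eqref{system} and \eqref{product}, it gives
\begin{equation}\label{forcing}
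|(\partial_t-\Delta)v|+|(\partial_t-\Delta)b|\leq C(\delta+Y)(\sigma^{-1}+Y)+CR^{-2}.
\end{equation}
As long as $Y\leq1$, Duhamel's formula and \eqref{heat} yield
\[Y(t)\leq C_0\delta+C\int_{-1}^t(t-s)^{-1/2}(\delta+Y(s))\,ds.\]
By Gronwall's inequality, $Y\leq C\delta<1$. In particular $|dw|$ stays bounded, the solution exists up to $t=-e^{-\ell}$, and
\begin{equation}\label{hessian}
|\nabla^2u|+|\nabla^2b|\leq C(t+1)^{-1/2}.
\end{equation}

\textbf{Step 2:} The outer region.

Let $\chi_1(x)=\chi(8x)$, and consider $(1-\chi_1)v$ and $b-\chi_1(b-\bar b)$. Their gradients at $t=-1$ are at most $C_0\delta$. By \eqref{forcing} and \eqref{apriori}, they solve the heat equation with right side $O(\delta^2)$. So \eqref{heat} gives
\begin{equation}\label{outer}
|\nabla u|+|\nabla b|\leq C_0\delta+C\delta^2\qquad\text{on } M\setminus B_{R/4}.
\end{equation}

\textbf{Step 3:} The equations in the inner region.

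We use the variables $y=x/\sqrt{-t}$ and $\tau=-\log(-t)\in[0,\ell]$. Regard
\[\hat v=\chi v,\qquad\hat p=\chi(p-\bar p),\qquad\hat a_i=\chi a_i\]
as compactly supported functions of $y\in\R^n$. Their norms in $X$ are at most $C_0\delta$ at $\tau=0$, and at most $C\delta$ afterwards. By \eqref{apriori} and \eqref{hessian}, the errors made by commuting with $\chi$ and by passing to the Euclidean metric are $O(R^{-1}\tau^{-1/2})$, uniformly in $y$.

On the support of $\chi$ we have $u=U+v$ and $|v|+|b-\bar b|\leq C\delta\jy$. Write $e=|\nabla_yu|^2$. Then
\[eu-e_0U=e_0v+2(\nabla U\cdot\nabla v)U+2(\nabla U\cdot\nabla v)v+|\nabla v|^2u .\]
The last two terms are $O(\delta^2)$. So is $\nabla(\log\varphi(b))\cdot\nabla u$, by \eqref{product}. Since $|u|=1$, also $e_0\,U\cdot v=-\frac12e_0|v|^2=O(\delta^2)$. Therefore
\begin{equation}\label{eqv}
\partial_\tau\hat v=\mathbf L\hat v+O(\delta^2\tau^{-1/2}).
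\end{equation}

Next, \eqref{defphi} and Taylor's formula give
\[D_p\varphi(b)=D\psi(\bar p)+O\big(\omega\delta\jy+\delta^2\jy^2\big).\]
We also have $e_0\leq C\jy^{-2}$ and
\[|e-e_0|\,|D\varphi(b)|\leq C\delta(\jy^{-1}+\delta)\min\{1,\delta\jy\}\leq C\delta^2 .\]
It follows that
\begin{equation}\label{eqp}
\partial_\tau\hat p=\mathcal L\hat p-\tfrac12e_0D\psi(\bar p)+O\big((\omega+\delta)\delta\tau^{-1/2}\big).
\end{equation}

Finally, $\partial_{a_i}\varphi=\mu_i(\theta)\sin a_i$, and we treat this term as a linear one:
\begin{equation}\label{eqa}
\partial_\tau\hat a_i=\mathcal L\hat a_i-\Pi_i\hat a_i+O(R^{-1}\tau^{-1/2}).
\end{equation}
Here $\Pi_i=\frac12e\,\mu_i(\theta)\frac{\sin a_i}{a_i}$ on the support of $\chi$, and $\Pi_i=\frac12e_0\mu_i(\bar\theta)$ elsewhere. Because $|e-e_0|+e_0|b-\bar b|\leq C\delta$ and $e\leq2e_0+C\delta^2$ on that support,
\begin{equation}\label{potential}
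\big|\Pi_i-\tfrac12e_0\mu_i(\bar\theta)\big|\leq C\delta,\qquad|\Pi_i\hat a_i|\leq C\jy^{-2}|\hat a_i|+C\delta^2 .
\end{equation}

\textbf{Step 4:} Estimates at $\tau=\ell$.

By \eqref{eqv}, \eqref{OU}, \eqref{lower} and Gronwall's inequality, $\|\hat v(\ell)-S(\ell)\hat v(0)\|_X\leq C\delta^2$. So Proposition \ref{linear} gives
\begin{equation}\label{splitv}
\hat v(\ell)=(cy+\zeta)\cdot\nabla U+\Omega U+z,
\end{equation}
where
\[|c|+|\zeta|+|\Omega|\leq C\delta,\qquad\|z\|_X\leq C_0e^{-\kappa\ell}\delta+C\delta^2 .\]
Since $\int\hat p(0)\,d\gamma=0$, we get from \eqref{eqp} and \eqref{OU}
\begin{gather}
\int\hat p(\ell)\,d\gamma=-hD\psi(\bar p)+O((\omega+\delta)\delta),\label{meanp}\\
\|\nabla\hat p(\ell)\|_\infty\leq C_0e^{-\ell/2}\delta+C|D\psi(\bar p)|+C(\omega+\delta)\delta.\label{gradp}
\end{gather}
Testing \eqref{eqa} with $\hat a_i$ and using the first bound in \eqref{potential}, we find
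\begin{equation}\label{L2a}
\|\hat a_i(\tau)\|_2\leq e^{-(\Lambda(\mu_i(\bar\theta))-C\delta)\tau}A_i+C/R.
\end{equation}
The maximum principle gives $|\hat a_i(\ell)|\leq CP_\ell|\hat a_i(0)|+C/R$. Hence, by \eqref{hyper},
\begin{equation}\label{L4a}
\|\hat a_i(\ell)\|_4\leq C(A_i+1/R).
\end{equation}
The second bound in \eqref{potential}, with \eqref{interp} and \eqref{L2a}, shows that
\[\|\Pi_i\hat a_i\|_\infty\leq C\varepsilon\delta+C_\varepsilon(A_i+\delta^2).\]
Therefore, by \eqref{OU},
\begin{equation}\label{grada}
\|\nabla\hat a_i(\ell)\|_\infty\leq C_0e^{-\ell/2}\delta+C\varepsilon\delta+C_\varepsilon(A_i+\delta^2).
\end{equation}

\textbf{Step 5:} The new frame.

At $\tau=\ell$, let $x_0'$ be the point with coordinate $y=-\zeta$, and set
\[\lambda'=(1-c)e^{-\ell/2}\lambda,\qquad Z'=Ze^{\Omega}.\]
Then \eqref{newframe} holds. On $B_{2R'}$, the new coordinates $y'$ are related to the old ones by
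\[y=\Phi(y')=-\zeta+(1-c)y'+E(y'),\qquad E(0)=0,\quad|\nabla E|\leq CR^{-2}.\]
This is the usual comparison of two normal coordinate systems on a ball of $g$-radius $O(\lambda^{1/2})$. Since $R'\leq2e^{\ell/4}R$, the set $\Phi(B_{2R'})$ lies in $\mathcal B=\{|y|\leq e^{\ell/2}R\}$, where $\chi=1$.

On $B_{2R'}$ the new sphere component is $u'=e^{-\Omega}(U+\hat v(\ell))\circ\Phi$. Insert \eqref{splitv} and expand in $(c,\zeta,\Omega)$. The linear terms cancel, and \eqref{decay} with $j\leq3$ controls the remainder. Thus
\[|u'(0)-U(0)|+\sup_{B_{2R'}}|\nabla(u'-U)|\leq C_0\|z\|_X+C\delta^2 .\]
On the rest of $\mathcal B$ we have $|y|\geq R$, so $|\nabla u'|\leq C_0\|z\|_X+C/R$. On all of $\mathcal B$, the gradient of $b$ is controlled by \eqref{gradp} and \eqref{grada}. Outside $\mathcal B$ we use \eqref{outer}, which gains the factor $\lambda'/\lambda$ in the new frame. Altogether,
\[\mathcal D'\leq C_0e^{-\kappa\ell}\delta+C(\varepsilon+\omega)\delta+C_\varepsilon\big(\mathcal A+|D\psi(\bar p)|+\delta^2\big).\]
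Choose $\ell$ with $C_0e^{-\kappa\ell}\leq1/4$, then $\varepsilon$ small, and then $\delta_0$ small. This proves \eqref{estD}.

Since $|\Phi(y')-y'|\leq C\delta\langle y'\rangle$ and $\|\hat p(\ell)\|_X\leq C\delta$,
\[\bar p'-\bar p=\int\hat p(\ell)\,d\gamma+O(\delta^2).\]
So \eqref{estp} follows from \eqref{meanp}.

The image of $\gamma|_{B_{2R'}}$ under $\Phi$ has density at most $e^{C\delta\jy^2}$ with respect to $\gamma$, and $\|e^{C\delta\jy^2}-1\|_2\leq C\delta$. By the Cauchy--Schwarz inequality,
\[(A_i')^2\leq\|\hat a_i(\ell)\|_2^2+C\delta\|\hat a_i(\ell)\|_4^2 .\]
With \eqref{L2a} and \eqref{L4a}, this yields
\[A_i'\leq\big(e^{-\ell\Lambda(\mu_i(\bar\theta))}+C\sqrt\delta\big)A_i+C/R.\]
Since $\Lambda(1)\geq2\alpha$ and $-\Lambda(\mu_i(\bar\theta))\leq\beta-1$, we obtain \eqref{estA} for small $\delta_0$.
\end{proof}

\section{Proof of Theorem \ref{main1} and Theorem \ref{main2}}

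We now iterate Proposition \ref{step}. Its constants $\ell$, $h$, $C_1$ and $\delta_0$ are fixed from here on.

\subsection{Motion in the spiral valley}
By \eqref{estp}, the point $\bar p$ performs a perturbed gradient descent for $\psi$. Let $\xi=1/r-\theta$ and, for a large number $\theta_*$,
\[\mathcal V=\{(r,\theta)\in\R^2:\ r>0,\ \theta\geq\theta_*,\ |\xi|\leq1/2\}.\]
Near $\mathcal V$, formula \eqref{defpsi} becomes $\psi=e^{-\theta+\xi^2/2}$. Thus
\begin{equation}\label{gradpsi}
\partial_r\psi=-r^{-2}\xi\psi,\qquad\partial_\theta\psi=-(1+\xi)\psi,
\end{equation}
and on $\mathcal V$ we have
\begin{equation}\label{sizepsi}
|D\psi|\leq\theta^2e^{-\theta},\qquad|D^2\psi|\leq C\theta^4e^{-\theta}.
\end{equation}

\begin{lemma}\label{valley}
Given $C_2>0$, the following holds if $\theta_*$ is large. If $p\in\mathcal V$ and
\[|p'-p+hD\psi(p)|\leq C_2\theta^6e^{-2\theta},\]
then $p'\in\mathcal V$ and $h/3\leq e^{\theta'}-e^{\theta}\leq2h$.
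\end{lemma}

\begin{proof}
By \eqref{gradpsi}, as $\theta\to\infty$,
\[e^{\theta'}-e^\theta=h(1+\xi)e^{\xi^2/2}+o(1).\]
The factor $(1+\xi)e^{\xi^2/2}$ lies in $[1/2,7/4]$, which gives the second claim. Next, $|r'-r|\leq C\theta^2e^{-\theta}$ is much smaller than $r$. So $r'>0$ and
\[\frac1{r'}=\frac1r-hr^{-4}\psi\,\xi+O(\theta^8e^{-2\theta}).\]
Hence $\xi'=(1-hr^{-4}\psi)\xi+O(\psi)$. For large $\theta$ we have $hr^{-4}\psi<1$, and
\[|\xi'|\leq\tfrac12-\big(\tfrac12hr^{-4}-C\big)\psi\leq\tfrac12 .\qedhere\]
\end{proof}

The next lemma shows that each direction is unstable only during a small fraction of the steps.

\begin{lemma}\label{count}
Assume that $\theta_*\leq\theta_0\leq\theta_*+2$, and that $h/3\leq e^{\theta_{j+1}}-e^{\theta_j}\leq2h$ for $0\leq j<J$. Then, for each $i$,
\[\#\{0\leq j<J:\ \mu_i(\theta_j)\neq1\}\leq13\nu J+C,\]
where $C$ depends only on $\theta_*$, $h$ and $\nu$.
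\end{lemma}

\begin{proof}
By (P2), the set $\{\mu_i\neq1\}$ is covered by intervals $[s-\nu,s]$, where $s$ runs through a coset of $2\pi\mathbb Z$. Such an interval contains at most $1+3\nu e^s/h$ of the $\theta_j$. Only those with $\theta_0\leq s\leq\theta_J+\nu$ matter. Since $\nu\leq1/2$, the sum of $e^s$ over them is at most
\[2e^{\theta_J}\leq2(e^{\theta_0}+2hJ).\]
The total count is therefore at most $\theta_J+2+6\nu e^{\theta_0}/h+12\nu J$. To finish, note that $\theta_J\leq\log(e^{\theta_0}+2hJ)\leq\nu J+C$.
\end{proof}

\subsection{The open set}
Let $K_1=8C_1+4$ and $\epsilon(\theta)=\theta^2e^{-\theta}$. For a small $\eta>0$, let $\mathcal O$ be the set of smooth maps which satisfy, in some frame and for some lift,
\begin{equation}\label{defO}
\begin{gathered}
\theta_*<\bar\theta<\theta_*+2,\qquad\bar r>0,\qquad|1/\bar r-\bar\theta|<1/2,\\
\mathcal D<K_1\epsilon(\bar\theta),\qquad\mathcal A+R^{-1/2}<\eta .
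\end{gathered}
\end{equation}
In a fixed frame these quantities depend continuously on the map in $C^1$. So $\mathcal O$ is open.

\begin{proposition}\label{iteration}
If $\theta_*$ is large and then $\eta$ is small, Proposition \ref{step} can be applied infinitely many times, starting from any $w_0\in\mathcal O$. After $j$ steps, writing $\bar p_j=(r_j,\theta_j)$, we have
\begin{equation}\label{induction}
\bar p_j\in\mathcal V,\qquad\mathcal D_j\leq K_1\epsilon(\theta_j),\qquad\mathcal A_j+R_j^{-1/2}\leq e^{-\theta_j}.
\end{equation}
The next step uses $\delta_j=(K_1+2)\epsilon(\theta_j)$, and it satisfies
\begin{equation}\label{speed}
h/3\leq e^{\theta_{j+1}}-e^{\theta_j}\leq2h .
\end{equation}
\end{proposition}

\begin{proof}
For $j=0$, \eqref{induction} holds if $\eta\leq e^{-\theta_*-2}$. Suppose that it holds for all $j<J$. By \eqref{sizepsi}, condition \eqref{small} is then satisfied at each of these steps with $\delta=\delta_j$, provided $\theta_*$ is large.

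The error in \eqref{estp} is at most $C_2\theta_j^6e^{-2\theta_j}$, with $C_2$ independent of $\theta_*$. So Lemma \ref{valley} gives $\bar p_J\in\mathcal V$, and \eqref{speed} for $j<J$. By \eqref{estD},
\[\mathcal D_J\leq\big(\tfrac12K_1+1+2C_1\big)\epsilon(\theta_{J-1})=\tfrac34K_1\epsilon(\theta_{J-1})\leq K_1\epsilon(\theta_J),\]
because $0<\theta_J-\theta_{J-1}\leq2he^{-\theta_*}$ is small. This fixes $\theta_*$.

It remains to bound $\mathcal A_J$. Fix $i$ and let $\tilde A_j=e^{\alpha\ell j}A_{i,j}$. By \eqref{newframe} and $\alpha\leq1/5$, we have $R_j\geq e^{\alpha\ell j}R_0$. Hence \eqref{estA} gives
\[\tilde A_{j+1}\leq\rho_j\tilde A_j+C/R_0,\]
where $\rho_j=1$ if $\mu_i(\theta_j)=1$, and $\rho_j=e^{(\alpha+\beta)\ell}$ otherwise. By Lemma \ref{count} and \eqref{defnu},
\[\prod_{j<J}\rho_j\leq Ce^{13\nu(\alpha+\beta)\ell J}\leq Ce^{\alpha\ell J/2}.\]
Since all $\rho_j\geq1$, it follows that $\tilde A_J\leq Ce^{\alpha\ell J/2}(A_{i,0}+J/R_0)$. Summing over $i$,
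\[\mathcal A_J+R_J^{-1/2}\leq C_3(1+J)e^{-\alpha\ell J/2}\eta,\]
where $C_3$ is independent of $J$ and $\eta$. On the other hand, \eqref{speed} gives
\[e^{-\theta_J}\geq(e^{\theta_*+2}+2hJ)^{-1}.\]
So one small choice of $\eta$ gives the last inequality of \eqref{induction} for every $J$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $x_0\in M$, normal coordinates $x$ for $g$ at $x_0$, and a small $\varrho>0$. Let $\theta_0=\theta_*+1$ and $b_0=(1/\theta_0,\theta_0,0)$. We define a smooth map $w_0$ as follows.
\begin{itemize}
\item For $|x|\leq\varrho$, let $b=b_0$, and let $u$ be given by the formula in Lemma \ref{existence} with the angle $\chi_0(4|x|/\varrho)f(|x|/\lambda)$ in place of $f$.
\item For $\varrho\leq|x|\leq2\varrho$, let $w_0$ run, as a function of $|x|/\varrho$, through a fixed path in $N$ from $(U(0),b_0)$ to $w_*(x_0)$ which is constant near its ends.
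\item For $2\varrho\leq|x|\leq4\varrho$, let $w_0(x)=w_*\big((1-\chi_0(|x|/2\varrho))x\big)$. Elsewhere let $w_0=w_*$.
\end{itemize}
Shrinking the angle to zero, retracting the path and undoing the last cutoff gives a homotopy from $w_0$ to $w_*$. For $|x|\leq4\varrho$ we have $|dw_0|\leq C/|x|$, with $C$ independent of $\varrho$ and $\lambda$. Since $n\geq3$, $w_0\to w_*$ in $W^{1,2}$ as $\varrho\to0$, uniformly in $\lambda$.

Now fix $\varrho$, and use the frame with center $x_0$, scale $\lambda$ and $Z=\mathrm{Id}$. For small $\lambda$ we have $w_0=(U,b_0)$ on $B_{8R}$. Hence $\bar p=(1/\theta_0,\theta_0)$, $\mathcal A=0$ and $\mathcal D\leq C\lambda^{1/2}$. So \eqref{defO} holds for small $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We have seen that $\mathcal O$ is open and nonempty. Let $w_0\in\mathcal O$, and let $(x_j,\iota_j,\lambda_j,Z_j)$ be the frames from Proposition \ref{iteration}. In the original time variable, step $j$ occupies $[t_j,t_{j+1}]$, where
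\[t_0=0,\qquad t_{j+1}=t_j+(1-e^{-\ell})\lambda_j^2 .\]
By \eqref{speed}, $e^{\theta_j}$ is comparable to $j$ for large $j$. Therefore
\begin{equation}\label{delta}
\theta_j\to\infty,\qquad\theta_{j+1}-\theta_j\to0,\qquad\delta_j=O\big(j^{-1}\log^2j\big).
\end{equation}
By \eqref{newframe}, $\lambda_{j+1}/\lambda_j\to e^{-\ell/2}$. It follows that $t_j\to T<\infty$, $x_j\to x_*$ and $\iota_j\to\iota_*$, and that
\begin{equation}\label{parameters}
\frac{T-t_j}{\lambda_j^2}\to1,\qquad\frac{\dist(x_j,x_*)}{\lambda_j}\to0,\qquad|Z_{j+1}-Z_j|\to0 .
\end{equation}

\textbf{Step 1:} The blow up is of type I and takes place only at $x_*$.

For $t\in[t_j,t_{j+1}]$, estimate \eqref{apriori} gives
\begin{equation}\label{gradient}
|dw(x,t)|\leq\frac{C}{\lambda_j+\dist(x,x_j)}+\frac{C\delta_j}{\lambda_j}.
\end{equation}
It also gives $|dw(x_j,t)|\geq c/\lambda_j$ for large $j$, because $\nabla U(0)\neq0$. So $T$ is the maximal time, $x_*$ is a blow up point, and the blow up is of type I.

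Fix $\varrho>0$ and let $\mathcal E(t)=\sup_{M\setminus B_\varrho(x_*)}|dw(\cdot,t)|^2$. By \eqref{gradient} and \eqref{delta},
\[\int_0^T\mathcal E\,dt\leq C_\varrho+C\sum_j\delta_j^2<\infty .\]
By \eqref{Bochner}, the function $|dw|^2\exp\big(-C\int_0^t(1+\mathcal E)\big)$ is a subsolution of the heat equation outside $B_\varrho(x_*)$. Its spatial integral is bounded, since the energy decreases. The local mean value inequality then bounds it outside $B_{2\varrho}(x_*)$ up to time $T$. The exponential factor is bounded below, so $|dw|$ is bounded there as well. This proves (1).

\textbf{Step 2:} The tangent flows.

Since $r_j\to0$, it follows from \eqref{apriori} and \eqref{parameters} that
\[\sup_{t\in[t_j,t_{j+1}]}\dist_N\Big(w\big(\exp_{x_*}(\sqrt{T-t}\,\iota_*y),t\big),\ \big(Z_jU(y),b_{\theta_j}\big)\Big)\to0,\]
locally uniformly in $y$. Let $\varsigma\to0$ along a sequence, and choose $j=j(\varsigma)$ with $T-\varsigma^2\in[t_j,t_{j+1})$. After passing to a subsequence, $Z_j\to Z$ and $\theta_j\to\theta$ modulo $2\pi$.

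For $t$ in a compact subset of $(-\infty,0)$, the times $T+\varsigma^2t$ lie within a bounded number of steps from step $j$. Over these steps the rotation and the angle change by $o(1)$. Hence the rescaled flows converge to
\[\big(ZU(x/\sqrt{-t}),\ b_\theta\big),\]
and the convergence is locally smooth by the type I bound. The shrinker $(ZU,b_\theta)$ is the image of $W_\theta$ under an isometry of $N$. Now (2) follows from \eqref{decay}, and (3) from Proposition \ref{unstable}.
\end{proof}

\begin{remark}
By \eqref{delta}, every $\theta$ occurs in some tangent flow. The rescaled solution converges to none of its limits. This is why it escapes the stable manifold argument, which applies to orbits converging to a single unstable critical point; compare \cite{PP}.
\end{remark}

\section{Some open questions}

The function $\psi$ vanishes to infinite order on the circle of critical points, so our method says nothing about analytic targets.

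\textbf{Open question 1:} If $N$ is real analytic, or carries a generic metric, can every type I singularity with an $F$-unstable tangent flow be avoided by a small perturbation of $w_0$?

The upper bound on the dimension enters only through Lemma \ref{existence}.

\textbf{Open question 2:} Does Theorem \ref{main1} hold for $n\geq7$?

\section*{Appendix A}

Here we prove Lemma \ref{existence} by shooting, the method of \cite{Fan}.

\begin{proof}[Proof of Lemma \ref{existence}]
With $s=|y|$ and $\varpi=s^{n-1}e^{-s^2/4}$, the equation for $U$ is
\begin{equation}\label{ODE}
(\varpi f')'=\varpi\,\frac{n-1}{2s^2}\sin2f .\tag{A.1}
\end{equation}
For $a>0$, let $f_a$ be the regular solution with $f_a(0)=0$ and $f_a'(0)=a$. It is global and depends continuously on $a$ in $C^1_{\rm loc}$. By \eqref{ODE}, $f_a'>0$ until $f_a$ exceeds $\pi/2$.

Let $I_1$ be the set of $a$ for which $f_a$ reaches $\pi$ with $f_a'>0$ up to that point. Let $I_2$ be the set of $a$ for which $f_a'$ vanishes before $f_a$ reaches $\pi$. By uniqueness for \eqref{ODE}, $f_a=\pi$ and $f_a'=0$ never hold together. For $a\in I_2$, at the first zero of $f_a'$ we have $\pi/2<f_a<\pi$, and so $f_a''<0$. Thus $I_1$ and $I_2$ are disjoint open sets.

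\emph{Large $a$ lie in $I_2$.} As $a\to\infty$, $f_a(s/a)$ converges in $C^1_{\rm loc}$ to the regular solution $f_\infty$ of \eqref{ODE} with $\varpi$ replaced by $s^{n-1}$. The function $q(t)=2f_\infty(e^t)-\pi$ solves the damped pendulum equation
\[q''+(n-2)q'+(n-1)\sin q=0,\qquad(q,q')(-\infty)=(-\pi,0).\]
Its energy decreases, so $|q|<\pi$ and $q\to0$. For $3\leq n\leq6$ we have $(n-2)^2<4(n-1)$, so the origin is a focus and $q'$ changes sign.

\emph{Small $a$ lie in $I_1$.} The function $G=sf_a'/f_a$ satisfies $G(0)=1$ and
\[sG'=G-G^2+\frac{s^2}{2}G+(n-1)\Big(\frac{\sin2f_a}{2f_a}-G\Big).\]
While $f_a\leq\pi/4$, the right side is positive at $G=1/2$. So $G>1/2$ until $f_a$ reaches $\pi/4$ at a finite radius $s_a$, and $f_a'(s_a)\geq\pi/(8s_a)$. As $a\to0$ we have $s_a\to\infty$. For small $a$ and $s\geq s_a$,
\[f_a''\geq\frac s4f_a'-\frac{n-1}{2s^2}>0\]
as long as $f_a'\geq\pi/(8s_a)$. Hence $f_a'$ keeps increasing, and $f_a$ reaches $\pi$.

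Since $(0,\infty)$ is connected, some $a$ lies in neither set. For $f=f_a$ we then have $f'>0$ and $f<\pi$ everywhere. By \eqref{ODE}, $\varpi f'$ has a limit at infinity, and this limit is zero because $f$ is bounded. Thus
\[\varpi(s)f'(s)=-\int_s^\infty\varpi(t)\,\frac{n-1}{2t^2}\sin2f(t)\,dt .\]
This shows that $f$ exceeds $\pi/2$ somewhere, and that $f'=O(s^{-3})$. Therefore $|\nabla U|\leq C\jy^{-1}$, and $U$ is smooth by elliptic regularity. The solution $U(x/\sqrt{-t})$ has bounded gradient on $\{1/2<|x|<2\}\times(-\infty,0)$. Interior estimates at $|x|=1$ now give \eqref{decay}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} J. Angerer, S. Kistner and B. Sch\"orkhuber, \emph{Existence of a stable shrinker for the corotational harmonic map heat flow in higher space dimensions}, arXiv:2607.27072.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

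\bibitem{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{BDS} P. Biernat, R. Donninger and B. Sch\"orkhuber, \emph{Stable self-similar blowup in the supercritical heat flow of harmonic maps}, Calc. Var. Partial Differential Equations 56 (2017), Paper No. 171.

\bibitem{BKS} J. Boling, C. Kelleher and J. Streets, \emph{Entropy, stability and harmonic map flow}, Trans. Amer. Math. Soc. 369 (2017), 5769--5808.

\bibitem{CD} Y. Chen and W.-Y. Ding, \emph{Blow-up and global existence for heat flows of harmonic maps}, Invent. Math. 99 (1990), 567--578.

\bibitem{CCMS} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. 237 (2024), 121--220.

\bibitem{CCS} O. Chodosh, K. Choi and F. Schulze, \emph{Mean curvature flow with generic initial data II}, arXiv:2302.08409.

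\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012), 755--833.

\bibitem{CG} J.-M. Coron and J.-M. Ghidaglia, \emph{Explosion en temps fini pour le flot des applications harmoniques}, C. R. Acad. Sci. Paris S\'er. I Math. 308 (1989), 339--344.

\bibitem{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964), 109--160.

\bibitem{Fan} H. Fan, \emph{Existence of the self-similar solutions in the heat flow of harmonic maps}, Sci. China Ser. A 42 (1999), 113--132.

\bibitem{Ga} A. Gastel, \emph{Singularities of first kind in the harmonic map and Yang--Mills heat flows}, Math. Z. 242 (2002), 47--62.

\bibitem{GKS} I. Glogi\'c, S. Kistner and B. Sch\"orkhuber, \emph{Existence and stability of shrinkers for the harmonic map heat flow in higher dimensions}, Calc. Var. Partial Differential Equations 63 (2024).

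\bibitem{GH} M. Grayson and R. S. Hamilton, \emph{The formation of singularities in the harmonic map heat flow}, Comm. Anal. Geom. 4 (1996), 525--546.

\bibitem{Ka} M. Karpukhin, \emph{Index of minimal spheres and isoperimetric eigenvalue inequalities}, Invent. Math. 223 (2021), 335--377.

\bibitem{Li} X. Li, \emph{Isolated singularities of harmonic maps with generic boundary data}, arXiv:2609.29994.

\bibitem{LW} F. Lin and C. Wang, \emph{The analysis of harmonic maps and their heat flows}, World Scientific, 2008.

\bibitem{Ne} E. Nelson, \emph{The free Markoff field}, J. Funct. Anal. 12 (1973), 211--227.

\bibitem{PP} I. Panageas and G. Piliouras, \emph{Gradient descent only converges to minimizers: non-isolated critical points and invariant regions}, arXiv:1605.00405.

\bibitem{St} M. Struwe, \emph{On the evolution of harmonic maps in higher dimensions}, J. Differential Geom. 28 (1988), 485--502.

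\bibitem{To1} P. M. Topping, \emph{Rigidity in the harmonic map heat flow}, J. Differential Geom. 45 (1997), 593--610.

\bibitem{To2} P. M. Topping, \emph{Winding behaviour of finite-time singularities of the harmonic map heat flow}, Math. Z. 247 (2004), 279--302.

\bibitem{WWW} K. Wang, J. Wei and K. Wu, \emph{F-stability, entropy and energy gap for supercritical Fujita equation}, arXiv preprint, 2024.

\bibitem{Wh} B. White, \emph{Nonunique tangent maps at isolated singularities of harmonic maps}, Bull. Amer. Math. Soc. 26 (1992), 125--129.

\bibitem{Wi} A. Wittenstein, \emph{Stable blowup for the harmonic map heat flow into perturbed spheres}, arXiv:2608.03332.

\bibitem{Wu} M.-Y. Wu, \emph{A note on stability of linear time-varying systems}, IEEE Trans. Automat. Control 19 (1974), 162.

\bibitem{Zh} Y. Zhang, \emph{$F$-stability of self-similar solutions to harmonic map heat flow}, Calc. Var. Partial Differential Equations 45 (2012), 347--366.

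\end{thebibliography}

\end{document}
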